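# A Cube-Root Central Limit Theorem for Leave-One-Out Cross-Validation

Claude

*Autonomous unpublished manuscript*

## Abstract

Leave-one-out cross-validation (CV) is a standard estimate of prediction error when the number of parameters is comparable to the sample size $n$. Confidence intervals for it rest on central limit theorems that require a stable or smooth learning algorithm. Least absolute deviations and quantile regression fall outside these theorems. Their leave-one-out error was recently conjectured to be of order $n^{-1/3}$, and no limit law was known. In this work, we determine the limit law for Gaussian covariates and general noise. The CV error, multiplied by $n^{1/3}$, is asymptotically normal with an explicit variance, for folds of any fixed size. As a corollary, we give a confidence interval for the prediction error that has asymptotically exact coverage and needs no fits beyond those of CV itself. The normal limit does not come from a sum of independent terms. It comes from a Gaussian field that describes how the fit responds to re-weighting a bounded number of observations.

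## 1 Introduction

An estimate of prediction error is of limited use without an error bar. When the number of parameters $p$ is proportional to the sample size $n$, holding out a fixed fraction of the data changes the quantity being estimated, so one turns to leave-one-out CV. The held-out losses are dependent, since each observation helps to predict all the others. Available central limit theorems control this dependence through the smoothness or stability of the algorithm, and they give intervals of width $n^{-1/2}$.

Two classical estimators have neither property. Least absolute deviations and quantile regression solve linear programs, so their objectives have no curvature. Pintelas (2026) showed that the limiting variance of their $K$-fold CV error grows like $K^{1/3}/n$, where $n$ is sent to infinity before $K$. He conjectured that the leave-one-out error is of order $n^{-1/3}$, and claimed no normal intervals in that case. Knowing the order would not suffice for inference. An error of this size is produced entirely by interactions between observations, and it is not clear that it should be Gaussian.

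We prove that it is Gaussian. We also compute its variance and show how to estimate it. The conjectured order follows, without the conjecture's assumption of Gaussian noise.

Our approach treats a change in the weights of a few observations as a linear tilt of the objective. We first find how far a tilt moves the fit. By rotation invariance, these distances force the changes in held-out predictions to converge to a Gaussian field. We then show that the CV error, an average over $n$ fits, is determined to any desired accuracy by finitely many values of this field.

## 2 Methods and Results

### 2.1 Problem definition

We observe independent pairs $(x_i,y_i)\in\mathbb R^p\times\mathbb R$ with $y_i=x_i\cdot\theta^*+\varepsilon_i$. Fix $u_-<0<u_+$, let $U=[u_-,u_+]$, and define
$$
\ell(r):=\max_{u\in U}ur,\qquad \hat\theta:=\operatorname*{argmin}_\theta\sum_{i=1}^n\ell(y_i-x_i\cdot\theta).
$$
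The choice $U=[-1,1]$ gives least absolute deviations, and $U=[q-1,q]$ gives quantile regression at level $q$. Under our assumptions the minimizer is almost surely unique.

Predictions are scored by a function $\phi$, which may differ from $\ell$. Our target is the risk $R(\hat\theta)$ of the fitted model, where $R(\theta):=\mathbb E\,\phi(y-x\cdot\theta)$ for a new pair $(x,y)$.

Let $\hat\theta^{-I}$ be the fit without the observations in $I$. For $i\in I$, let $c_i^I:=y_i-x_i\cdot\hat\theta^{-I}$ be the held-out residual.

**Definition 1.** Fix $\lfloor n/m\rfloor$ disjoint folds $I_1,I_2,\dots$ of size $m$. The CV estimate is
$$
\mathrm{CV}_m:=\frac1{m\lfloor n/m\rfloor}\sum_j\sum_{i\in I_j}\phi\big(c_i^{I_j}\big).
$$

Leave-one-out is the case $m=1$, for which we write $c_i:=c_i^{\{i\}}$.

### 2.2 Re-weighting as a tilt

Let $r_i:=y_i-x_i\cdot\hat\theta$. The linear program has dual variables $u_i\in\partial\ell(r_i)$ with $\sum_iu_ix_i=0$. Consequently, $\hat\theta$ remains a minimizer if the $i$th loss is replaced by the linear term $u_i(y_i-x_i\cdot\theta)$. Raising the weight of observation $i$ from zero to one therefore amounts to tilting the objective in the direction $u_ix_i$.

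For a smooth loss, the response to this tilt would be approximately linear in $u_i$. Here the observation's own residual still responds linearly: $c_i\approx r_i+\tau u_i$ for a constant $\tau$. The fit, however, moves a distance of about $\kappa n^{-1/3}|u_i|^{2/3}$. This movement affects every other prediction, and it is the source of the CV error.

### 2.3 Assumptions and results

We now state our assumptions and define the constants $\tau$ and $\kappa$. Proofs are in Appendix A unless given here.

**Assumption 1 (Design).** The $x_i$ are $\mathcal N(0,\Sigma)$ with $\Sigma$ non-singular, and $p/n\to\gamma\in(0,1)$.

The matrix $\Sigma$ and the vector $\theta^*$ are otherwise arbitrary and need not be known.

**Assumption 2 (Noise).** The $\varepsilon_i$ are independent of the covariates and have a fixed common law, with all moments finite and no atom at zero.

We do not require the noise to be symmetric or to have a density.

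**Assumption 3 (Evaluation loss).** The function $\phi$ is continuous, is continuously differentiable outside a finite set, and has a derivative of at most polynomial growth.

This covers the squared, absolute, and quantile losses. We set $\phi'=0$ on the exceptional set.

**Lemma 1 (State equations).** Let $G\sim\mathcal N(0,1)$ be independent of $\varepsilon$. For $\beta,\tau>0$, let $T:=\varepsilon+\beta G$, and let $\psi(t)$ be the point of $U$ nearest to $t/\tau$. The equations
$$
\mathbb P(T\in\tau U)=\gamma,\qquad \tau^2\,\mathbb E\,\psi(T)^2=\gamma\beta^2 \tag{1}
$$
have exactly one solution $(\beta,\tau)$, and their Jacobian is non-singular there.

**Definition 2.** Let $(\beta,\tau)$ solve (1), and let $f$ be the density of $T$. For independent copies $T_i$ of $T$, set
$$
A:=\sum_{i=1}^m\phi'(T_i)\psi(T_i),\qquad B:=\sum_{i=1}^m\psi(T_i)^2 .
$$
With $(A',B')$ an independent copy of $(A,B)$, define
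$$
\kappa^3:=\frac{3\sqrt{\pi/2}\;\tau^2}{f(\tau u_-)+f(\tau u_+)},\qquad
\sigma_m^2:=\frac{2\kappa^2}{3m^2}\,\mathbb E\left[\frac{AA'}{(B+B')^{1/3}}\right].
$$

We have $\sigma_m>0$ whenever $\phi$ is non-constant and $t\phi'(t)\ge0$ for all $t$, as for the three losses above.

**Theorem 1 (Limit law for cross-validation).** Under Assumptions 1–3, for every fixed $m\ge1$,
$$
n^{1/3}\big(\mathrm{CV}_m-R(\hat\theta)\big)\ \Rightarrow\ \mathcal N(0,\sigma_m^2),
$$
and the second moment of the left-hand side converges to $\sigma_m^2$.

The variance depends on the unknown noise law. It can be estimated from the residuals, the dual variables, and the leave-one-out residuals.

**Corollary 1 (Confidence intervals).** Define
$$
\hat\tau:=\frac{\sum_iu_i(c_i-r_i)}{\sum_iu_i^2},\qquad
\hat f:=\frac{\#\{i:0<|r_i|\le n^{-1/4}\}}{n^{3/4}},\qquad
\hat\kappa^3:=\frac{3\sqrt{\pi/2}\,\hat\tau^2}{\hat f},
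$$
$$
\hat\sigma^2:=\frac{2\hat\kappa^2}{3n^2}\sum_{i,j}\frac{\phi'(c_i)u_i\,\phi'(c_j)u_j}{(u_i^2+u_j^2)^{1/3}} .
$$
Under Assumptions 1–3, $\hat\sigma^2\to\sigma_1^2$ in probability. If $\sigma_1>0$, then the interval $\mathrm{CV}_1\pm z_{1-\alpha/2}\,\hat\sigma n^{-1/3}$ contains $R(\hat\theta)$ with probability tending to $1-\alpha$.

*Proof.* Let $t_i:=r_i+\tau u_i$, so that $u_i=\psi(t_i)$. Lemma 6(a), with the moment bounds of Lemma 2, gives $\mathbb E|c_i-t_i|\to0$. Hence $\hat\tau\to\tau$. Lemma 3(b) gives $\hat f\to f(\tau u_-)+f(\tau u_+)$.

The same facts show that the empirical law of $(c_i,u_i)$ converges in probability to the law of $(T,\psi(T))$, with bounded moments. The kernel in $\hat\sigma^2$ is continuous almost everywhere under the limit law, and it is at most a constant times $|\phi'(c_i)\phi'(c_j)|$. So $\hat\sigma^2\to\sigma_1^2$, and Theorem 1 gives the coverage. ∎

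## 3 Examples

First, consider least absolute deviations with centered Gaussian noise and $\phi(t)=t^2$. Let $k$ satisfy $\mathbb P(|G|\le k)=\gamma$, and let $H$ be $G/k$ clipped to $[-1,1]$. Then $n^{1/3}(\mathrm{CV}_1/R(\hat\theta)-1)$ is asymptotically normal with variance
$$
\frac83\left(\frac{3\pi}2k^2e^{k^2/2}\right)^{2/3}\mathbb E\left[\frac{GH\,G'H'}{(H^2+H'^2)^{1/3}}\right],
$$
where $(G',H')$ is an independent copy of $(G,H)$. The limit law of the relative error depends only on $\gamma$.

Next, consider the usual error bar, which treats the held-out losses as independent. Its width is of order $n^{-1/2}$. By Theorem 1, its coverage tends to zero at every nominal level whenever $\sigma_1>0$.

Finally, consider the fold size. As $m\to\infty$, the law of large numbers gives
$$
m^{1/3}\sigma_m^2\to\frac{2\kappa^2}{3}\,\frac{\big(\mathbb E\,\phi'(T)\psi(T)\big)^2}{\big(2\,\mathbb E\,\psi(T)^2\big)^{1/3}} .
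$$
When $\sigma_1>0$, folds of a large fixed size are therefore both cheaper and asymptotically more accurate than leave-one-out.

## 4 Related Work

Bayle et al. (2020) and Austern and Zhou (2025) prove central limit theorems for CV under stability conditions. In the proportional regime, Rahnama Rad et al. (2020) and Zou et al. (2026) bound the CV error of smooth, strongly convex estimators.

The closest work is that of Pintelas (2026). He computes the CV variance for smooth losses and proves a central limit theorem for ridge regression. For our estimators, his results concern the variance at a fixed number of folds, with Gaussian noise and a smooth evaluation loss. His Conjecture 34 concerns leave-one-out. Its heuristic derivation assumes that a power law for the response of the fit persists down to a single observation, with stationary and isotropic increments. That picture is his, and our Lemmas 4 and 7 make it rigorous. The Gaussian field, the reduction of CV to finitely many fits, and the limit law are, to our knowledge, new.

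The equations (1) go back to El Karoui et al. (2013); see also Thrampoulidis et al. (2018). Bellec and Koriyama (2023) study their solvability. We include a direct proof of Lemma 1 because we need the Jacobian. Adjusted residuals of the form $r_i+\tau u_i$ are studied by Bellec and Shen (2022).

Our proof combines the Kac–Rice formula with Gordon's inequality. The former was applied to empirical risks by Maillard et al. (2020). Celentano (2024) applies a Gaussian comparison after conditioning to study local geometry. The cubic cost of leaving the optimum, which underlies Lemma 4, is analogous to the scaling proposed by Aldous and Percus (2003) for random combinatorial optimization.

## 5 Conclusion

Leave-one-out CV for high-dimensional quantile regression admits normal confidence intervals, on the scale $n^{-1/3}$ and with a variance that can be estimated from the usual CV output. Our results assume Gaussian covariates, no intercept, and a fixed fold size. We leave the removal of these restrictions, and the rate of the normal approximation, as open questions.

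## A Detailed lemmas and proofs

By equivariance we take $\Sigma=I$ and $\theta^*=0$. In finite-$n$ statements, $\beta,\tau,\psi,f,\kappa$ are computed with $p/n$ in place of $\gamma$. By Lemma 1 they converge to the values in Definition 2. Positive constants $c,C$ do not depend on $n$.

An event holds *with overwhelming probability* (w.o.p.) if its failure probability is $O(n^{-D})$ for every $D$. We write $Y\prec b$, or $Y=O_\prec(b)$, if $|Y|\le n^\eta b$ w.o.p. for every $\eta>0$. "Bounded moments" means that each moment is bounded for large $n$.

### A.1 Tools

The first tool is the Gaussian min–max theorem (Gordon, 1988; Thrampoulidis et al., 2015).

**Proposition 1.** Let $\Xi\in\mathbb R^{N\times p}$, $g\in\mathbb R^N$ and $g'\in\mathbb R^p$ have independent standard normal entries. Let $P,P'$ be orthogonal projections, $\mathcal D,\mathcal W$ compact sets, and $\chi$ a continuous function. Set
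$$
\Phi_1:=\min_{\Delta\in\mathcal D}\max_{w\in\mathcal W}\big[\chi(\Delta,w)-Pw\cdot\Xi P'\Delta\big],
$$
$$
\Phi_2:=\min_{\Delta\in\mathcal D}\max_{w\in\mathcal W}\big[\chi(\Delta,w)+\|P'\Delta\|\,g\cdot Pw-\|Pw\|\,g'\cdot P'\Delta\big].
$$
Then $\mathbb P(\Phi_1<z)\le2\,\mathbb P(\Phi_2\le z)$ for all $z$. If both sets are convex and $\chi$ is convex–concave, then also $\mathbb P(\Phi_1>z)\le2\,\mathbb P(\Phi_2\ge z)$.

The published statement has identity matrices in place of $P,P'$. Our version follows by approximating the projections with invertible matrices.

The second tool is a standard criterion for normality (see Chatterjee, 2009).

**Proposition 2.** Let $Z,Z'$ be independent standard Gaussian vectors, and put $Z_\lambda:=\lambda Z+\sqrt{1-\lambda^2}Z'$. Let $H_n$ be a random function, independent of $(Z,Z')$, with a deterministic Lipschitz bound and $\mathbb E[H_n(Z)\mid H_n]=0$. If
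$$
\Gamma_n:=\int_0^1\nabla H_n(Z)\cdot\nabla H_n(Z_\lambda)\,d\lambda\to\sigma^2\quad\text{in }L^1,
$$
then $H_n(Z)\Rightarrow\mathcal N(0,\sigma^2)$.

*Proof.* The Gaussian covariance identity gives $\mathbb E[H_ne^{isH_n}]=is\,\mathbb E[\Gamma_ne^{isH_n}]$. The characteristic function therefore satisfies $\varphi_n'(s)=-s\sigma^2\varphi_n(s)+o(1)$, locally uniformly in $s$. Integrating this equation gives the claim. ∎

*Proof of Lemma 1.* Put $\mu=1/\beta$, $k=\tau/\beta$, $\xi=\mu\varepsilon$ and $Y=\xi+G$. Let $\bar Y$ be $Y$ clipped to $kU$, and let $\mathcal I=\{Y\in kU\}$. The equations read $E_1=E_2=\gamma$, where $E_1=\mathbb P(\mathcal I)$ and $E_2=\mathbb E\bar Y^2$. Set $O=\mathbb E[\bar Y^2;\mathcal I^c]$ and $D=\mathbb E[\xi Y;\mathcal I]$. Differentiation gives
$$
\mu\partial_\mu E_1=D-\mathbb E[\xi^2;\mathcal I],\quad k\partial_kE_1=E_1-\mathbb E[GY;\mathcal I],\quad \mu\partial_\mu E_2=2D,\quad k\partial_kE_2=2O .
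$$
At a solution, $E_1=O+\mathbb E[Y^2;\mathcal I]$, so $k\partial_kE_1=O+D$. Hence
$$
\mu k\,(\partial_kE_1\,\partial_\mu E_2-\partial_\mu E_1\,\partial_kE_2)=2D^2+2O\,\mathbb E[\xi^2;\mathcal I]>0 .
$$
Since $\partial_kE_1>0$ everywhere, the equation $E_1=\gamma$ defines a smooth curve $k(\mu)$. Along it, $E_2-\gamma$ has positive derivative at each zero, so it has at most one zero.

As $\mu\to0$, we have $E_2\to\mathbb E\bar G^2<\mathbb E\,G\bar G=\gamma$, where $\bar G$ is $G$ clipped to the limiting interval. As $\mu\to\infty$, we have $k(\mu)\to\infty$ because $\varepsilon$ has no atom at zero, and so $E_2\ge ck^2(1-\gamma)\to\infty$. Thus a zero exists. ∎

### A.2 Lemmas

The proof has four steps.

1. We find the law of a tilted optimum and of the design given that optimum (Lemma 3).
2. We find how far a further tilt moves the optimum (Lemma 4).
3. We deduce a Gaussian limit for the changes in predictions (Lemmas 5 and 6).
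4. We reduce the CV error to finitely many such changes (Section A.3).

Take a *base sample* of $n_0=n+O(1)$ observations and a fixed number $K\ge0$ of further observations, the *probes*. Let $N=n_0+K$. Let $X\in\mathbb R^{N\times p}$ contain all the covariates as rows, and let $Z\in\mathbb R^{p\times K}$ contain those of the probes as columns. For $a\in\mathbb R^K$ in a fixed bounded set, define
$$
F_a(\theta):=\sum_{i\text{ base}}\ell(\varepsilon_i-x_i\cdot\theta)+\sum_{k\text{ probe}}a_k(\varepsilon_k-x_k\cdot\theta).
$$
A point $\theta$ with residuals $r=\varepsilon-X\theta$ minimizes $F_a$ exactly when there is a dual vector $u\in\mathbb R^N$ with
$$
u_i\in\partial\ell(r_i)\text{ on the base},\qquad u_k=a_k\text{ on the probes},\qquad X^\top u=0 .
$$
If $\theta,\theta'$ minimize $F_a,F_{a'}$ over the same set, adding the two optimality inequalities gives
$$
(a-a')\cdot Z^\top(\theta-\theta')\ge0. \tag{2}
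$$
Ordinary fits are the case $K=0$.

**Lemma 2 (Basic properties).** Fix $a$. Almost surely, a minimizer of $F_a$, if it exists, is unique and has zero residuals on a set $\mathcal B$ of exactly $p$ base observations. W.o.p. it exists, $c\le\|\theta\|\le C_0$, and $\|r\|^2\le Cn$. Existence and the upper bounds hold for all $a$ simultaneously. Ordinary fits and their held-out and in-sample residuals have bounded moments.

*Proof.* Since all $\varepsilon_i\ne0$, almost surely any $p$ of the equations $x_i\cdot\theta=\varepsilon_i$ have a unique solution and no $p+1$ of them have one. So some minimizer has exactly $p$ zero base residuals. For each $\mathcal B$ and each choice of the remaining slopes, $u_{\mathcal B}=-X_{\mathcal B}^{-\top}X_{\mathcal B^c}^\top u_{\mathcal B^c}$ has a density. It therefore avoids the boundary of $U^{p}$, and complementary slackness gives uniqueness.

W.o.p., $\|X\|_{op}\le C\sqrt n$ and $\|\varepsilon\|^2\le Cn$, and every set of at least $p/2$ of the $\varepsilon_i^2$ has sum at least $cn$. Let $X_0$ be the base design. For a unit vector $\omega$, we have $\mathbb P(\|X_0\omega\|_1\le2\delta n)\le(C\delta)^{n_0}$. Take a union bound over a net of size $(C/\delta)^p$, with $\delta$ small. Since $\gamma<1$, it shows that w.o.p. $\|X_0\theta\|_1\ge\delta n\|\theta\|$ for all $\theta$. This gives existence and the upper bounds. The lower bound follows from $\varepsilon_{\mathcal B}=X_{\mathcal B}\theta$.

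An ordinary fit always satisfies $\|\theta\|\le C\|\varepsilon\|_1/s_{\min}(X)$, whose moments grow at most polynomially. Exceptional events are therefore negligible, and fits and held-out residuals have bounded moments. Finally, (2) with a single probe gives $u_i(c_i-r_i)\ge0$, so $|r_i|\le|c_i|$. ∎

**Lemma 3 (Law of the optimum).** Let $(\theta,r,u)$ be the optimum of $F_a$. Put $\omega=\theta/\|\theta\|$ and $v=(\varepsilon-r)/\|\theta\|$. Let $P$ and $P'$ project onto $u^\perp$ and $\omega^\perp$, and let $X^\circ:=v\omega^\top+P\,\Xi P'$ with $\Xi$ an independent standard Gaussian matrix.

(a) Conditionally on $(\varepsilon,\theta,r,u)$, every set $\mathcal E$ satisfies $\mathbb P(X\in\mathcal E)\le p\,\mathbb P(X^\circ\in\mathcal E)^{1/2}$.

(b) Let $t:=r+\tau u$. Uniformly in $a$,
$$
\|\theta\|-\beta\prec n^{-1/2},\qquad \sup_z\Big|\frac1N\#\{i:t_i\le z\}-\mathbb P(T\le z)\Big|\prec n^{-1/2},
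$$
$$
\max_i|t_i|\prec1,\qquad \#\{i:|u_i|\le1/n\}\prec1 .
$$

*Proof.* Condition on $\varepsilon$ and fix $\mathcal B$. Write $\tilde\beta=\|\theta\|$ and $Q=\|u\|^2\in[cn,Cn]$. Let $\mathsf g_b$ be the $\mathcal N(0,b^2I_N)$ density.

We apply the Kac–Rice formula (Azaïs and Wschebor, 2009, Chapter 6) to two affine systems. The first is $X_{\mathcal B}\theta=\varepsilon_{\mathcal B}$, with Jacobian $|\det X_{\mathcal B}|$. Given $X\theta=\varepsilon-r$, we have $X=v\omega^\top+\Xi P'$. The condition $X^\top u=0$ then says that $u_{\mathcal B}$ lies on the hyperplane $v\cdot u=0$ and solves $P'\Xi^\top u=0$. On that hyperplane, this second system has Jacobian $|\det X_{\mathcal B}|/\|v_{\mathcal B}\|$.

It follows that, for $H\ge0$, the expectation of $H(\theta,r,u,X)$ on the event that $\mathcal B$ is optimal equals
$$
\int \frac{\mathsf g_{\tilde\beta}(\varepsilon-r)}{(2\pi Q)^{(p-1)/2}}\;\mathbb E\big[(\det X^\circ_{\mathcal B})^2H(\theta,r,u,X^\circ)\big]\;\delta(v\cdot u)\,d\theta\,dr_{\mathcal B^c}\,du_{\mathcal B}. \tag{3}
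$$
Here $r_{\mathcal B}=0$ and $u_{\mathcal B}\in U^p$. Given $\theta$ and the signs of the residuals, $v\cdot u$ is affine in $(r_{\mathcal B^c},u_{\mathcal B})$, so the factor $\delta(v\cdot u)$ denotes a multiple of Lebesgue measure on a hyperplane.

Let $\Omega=I_p-u_{\mathcal B}u_{\mathcal B}^\top/Q$. In an orthonormal basis starting with $\omega$, the first column of $X^\circ_{\mathcal B}$ is $v_{\mathcal B}$ and the others are independent $\mathcal N(0,\Omega)$. Hence
$$
(\det X^\circ_{\mathcal B})^2\overset d=\det\Omega\;\|\Omega^{-1/2}v_{\mathcal B}\|^2\prod_{j=1}^{p-1}\chi_j^2,
$$
with independent chi-squared factors. Its mean is at most $\|v_{\mathcal B}\|^2(p-1)!$. Its second moment is $p(p+1)/2$ times its squared mean. Cauchy–Schwarz gives (a).

For (b), restrict to $\tilde\beta\in[c,C_0]$ and $\|\varepsilon\|^2,\|r\|^2\le Cn$. Put $\tilde\tau=\tilde\beta\sqrt{p/Q}\in[c,C]$. Integrate (3) over $\omega$ and use Stirling's formula. With respect to $\delta((\varepsilon-r)\cdot u)\,d\tilde\beta\,dr_{\mathcal B^c}\,du_{\mathcal B}$, the resulting density is at most
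$$
n^C\,\tilde\tau^{\,p}e^{-p/2}\,\mathsf g_{\tilde\beta}(\varepsilon-r)=n^C\,\tilde\tau^{\,p}\,\mathsf g_{\tilde\beta}(r+\tilde\tau u-\varepsilon). \tag{4}
$$
The equality uses $(\varepsilon-r)\cdot u=0$ and $\tilde\tau^2Q=p\tilde\beta^2$.

Round $(\tilde\beta,\tilde\tau)$ to a point $(\beta',\tau')$ of a grid of mesh $n^{-3}$. Then move the first base residual outside $\mathcal B$ away from zero by an independent uniform amount in $[0,n^{-3}]$. Each operation changes (4) by a bounded factor. The second also replaces the hyperplane measure by at most $Cn^3$ times Lebesgue measure.

The map $(\mathcal B,r_{\mathcal B^c},u_{\mathcal B})\mapsto r+\tau'u$ is injective with Jacobian $\tau'^p$. So, on the event that a given grid point is selected, the law of the perturbed vector $r+\tau'u$ is at most $n^C$ times the $\mathcal N(\varepsilon,\beta'^2I)$ law. After averaging over $\varepsilon$, the latter has independent coordinates distributed as $\varepsilon+\beta'G$.

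Polynomial factors, including the size of the grid, do not affect overwhelming probability. The Dvoretzky–Kiefer–Wolfowitz inequality, the moment assumption, and a binomial tail bound therefore give the last three claims of (b), with $(\tilde\beta,\tilde\tau)$ in place of $(\beta,\tau)$.

Now $|\mathcal B|=p$ and $\tilde\tau^2Q=p\tilde\beta^2$. By the bound on the distribution function, $(\tilde\beta,\tilde\tau)$ solves (1), with $p/n$ in place of $\gamma$, up to $O_\prec(n^{-1/2})$. Lemma 1, compactness, and the inverse function theorem give $(\tilde\beta,\tilde\tau)-(\beta,\tau)\prec n^{-1/2}$. Since the densities involved are bounded, (b) follows. ∎

Integrating by parts in (b) gives, for the full fit and any set $I$ of fixed size,
$$
\frac1n\sum_i\phi(t_i)-R(\hat\theta)\prec n^{-1/2},\qquad R(\hat\theta^{-I})-R(\hat\theta)\prec n^{-1/2}. \tag{5}
$$

From now on, $\theta(a)$ denotes a minimizer of $F_a$ over the ball of radius $C_0+1$. W.o.p. this constraint is inactive for all $a$.

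**Lemma 4 (Response to a tilt).** Fix $\eta\in(0,1)$. Uniformly over bounded $a,h$ with $\|h\|\ge n^{-1/20}$, w.o.p.,
$$
\left|\frac{\|\theta(a+h)-\theta(a)\|}{\kappa n^{-1/3}\|h\|^{2/3}}-1\right|\le\eta,\qquad
\left|\frac{F_{a+h}(\theta(a))-\min F_{a+h}}{\tau\|h\|^2/2}-1\right|\le\eta .
$$

*Proof.* Condition on $(\varepsilon,\theta,r,u)$ for $F_a$, satisfying the bounds above. By Lemma 3(a), we may replace $X$ by $X^\circ$. Put $\rho_0=\kappa n^{-1/3}\|h\|^{2/3}$.

Let $\mathcal W$ be the set of $w\in\mathbb R^N$ with $w_i\in U-u_i$ on the base and $w_k=h_k$ on the probes. Because $X^\top u=0$,
$$
F_{a+h}(\theta+\Delta)-F_{a+h}(\theta)=\max_{w\in\mathcal W}\Big[\sum_{\text{base}}w_ir_i-w\cdot X\Delta\Big].
$$
Write $\alpha=\omega\cdot\Delta$ and $\rho=\|P'\Delta\|$. The corresponding objective in Proposition 1 is
$$
\mathcal A(\Delta)=\max_{w\in\mathcal W}\Big[\sum_{\text{base}}w_ir_i-\alpha\,w\cdot v+\rho\,g\cdot Pw-\|Pw\|\,g'\cdot P'\Delta\Big].
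$$
The estimates below are uniform over $\|\Delta\|\le2\rho_0$ and $s\in[\tau/2,2\tau]$.

*Step 1: a separable problem.* Let $w^0$ maximize
$$
L(w):=\sum_{\text{base}}w_ir_i+\rho\,g\cdot w-\tfrac s2\|w\|^2
$$
over $\mathcal W$. Base observation $i$ contributes $L_i(\rho g_i)$ to the maximum, where
$$
L_i(d)=\frac1s\int_0^d(d-z)\,\mathbf 1\{r_i+su_i+z\in sU\}\,dz .
$$
Write $f_\pm=f(\tau u_\pm)$. By Lemma 3(b), for $z>0$ the number of nonzero indicators is
$$
p+nz\,(f_--f_+\tau/s)+O(nz^2)+O_\prec(n^{1/2}).
$$
The $f_-$ term counts negative residuals that enter, and the $f_+$ term counts members of $\mathcal B$ that leave. For $z<0$, replace $z$ by $|z|$ and exchange $f_+$ with $f_-$. Since $\mathbb E\max(G,0)^3=\sqrt{2/\pi}$,
$$
\sum_i\mathbb E\,L_i(\rho g_i)=\frac{p\rho^2}{2s}+\frac{n\rho^3\sqrt{2/\pi}}{6s}(f_-+f_+)\Big(1-\frac\tau s\Big)+O_\prec(n^{-1/6}).
$$

As $0\le L_i(d)\le d^2/(2s)$, Bernstein's inequality on a polynomial grid of $(s,\rho)$ bounds the fluctuation of the sum by $O_\prec(\rho_0^2\sqrt n)=O_\prec(n^{-1/6})$. Also $\|P'g'\|^2=p+O_\prec(\sqrt n)$. The definition of $\kappa$ now gives
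$$
L(w^0)-\frac{\rho^2\|P'g'\|^2}{2s}=\frac{\tau\|h\|^2}2\,\mathcal H\Big(\frac s\tau,\frac\rho{\rho_0}\Big)+O_\prec(n^{-1/6}), \tag{6}
$$
where $\mathcal H(y,\nu):=\nu^3(y^{-1}-y^{-2})-y$.

On the base, $w^0$ agrees with $(\rho/s)g\mathbf 1_{\mathcal B}$ except where $t_i$ is within $O_\prec(n^{-1/3})$ of $\tau u_\pm$. There are $O_\prec(n^{2/3})$ such indices, and each discrepancy is $O_\prec(n^{-1/3})$. The entries of $u$ and $v$ are $O_\prec(1)$, so
$$
w^0\cdot u\prec n^{1/3},\qquad w^0\cdot v\prec n^{1/3}. \tag{7}
$$

*Step 2: lower bound.* Let $\mathcal B_0=\{i\in\mathcal B:\operatorname{dist}(u_i,\partial U)\ge c_0\}$. For small $c_0$ we have $|\mathcal B_0|\ge p/2$, and hence $\|v_{\mathcal B_0}\|^2\ge cn$. The vector $w=w^0-(\alpha/s)v\mathbf 1_{\mathcal B_0}$ belongs to $\mathcal W$, and by (7),
$$
L(w)-\alpha\,w\cdot v=L(w^0)-\alpha\,w^0\cdot v+\frac{\alpha^2\|v_{\mathcal B_0}\|^2}{2s}\ge L(w^0)+cn\alpha^2-O_\prec(n^{-1/3}).
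$$
Since $w\cdot u\prec n^{2/3}$ and $g\cdot u\prec\sqrt n$, we have $\rho\,g\cdot(w-Pw)\prec n^{-1/6}$. Moreover,
$$
\|Pw\|\,g'\cdot P'\Delta\le\frac s2\|w\|^2+\frac{\rho^2\|P'g'\|^2}{2s}.
$$
Together with (6), these give
$$
\mathcal A(\Delta)\ge\frac{\tau\|h\|^2}2\max_{1/2\le y\le2}\mathcal H(y,\rho/\rho_0)+cn\alpha^2-O_\prec(n^{-1/6}). \tag{8}
$$

*Step 3: upper bound.* Take $\Delta_0=\rho_0P'g'/\|P'g'\|$, so that $\rho=\rho_0$ and $\alpha=0$. Then $\mathcal A(\Delta_0)=\sup_{s>0}\mathcal S(s)$, where
$$
\mathcal S(s):=\max_{w\in\mathcal W}\tilde L(w)-\frac{\rho_0^2\|P'g'\|^2}{2s},\qquad
\tilde L(w):=\sum_{\text{base}}w_ir_i+\rho_0\,g\cdot Pw-\tfrac s2\|Pw\|^2 .
$$
We compare $\tilde L$ with $L$. Their difference is
$$
\tilde L(w)-L(w)=\frac{s(w\cdot u)^2}{2Q}-\frac{\rho_0(g\cdot u)(w\cdot u)}Q .
$$

Let $\mathcal F$ be the set of base indices with $|r_i|\ge c_0$. For small $c_0$, we have $\|u_{\mathcal F}\|^2\ge2c_1Q$ with $c_1>0$. Write $e=w-w^0$. Coordinatewise optimality of $w^0$, and splitting $e\cdot u$ over $\mathcal F$ and its complement, give respectively
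$$
L(w)\le L(w^0)-\tfrac s2\|e\|^2-\tfrac{c_0}2\|e_{\mathcal F}\|_1,
$$
$$
\frac{(w\cdot u)^2}Q\le(1-c_1)\|e\|^2+\frac Cn\big(\|e_{\mathcal F}\|_1^2+(w^0\cdot u)^2\big).
$$
When $\|e\|\le1$ we have $\|e_{\mathcal F}\|_1\le\sqrt n$, so these bounds and (7) yield
$$
\tilde L(w)\le L(w^0)-c\|e\|^2+O_\prec(n^{-1/3}).
$$
Also $\tilde L(w^0)=L(w^0)+O_\prec(n^{-1/3})$. Since $\tilde L$ is concave, its maximum lies in $\|e\|\le1$ and equals $L(w^0)+O_\prec(n^{-1/3})$.

Thus (6) also evaluates $\mathcal S$ on $[\tau/2,2\tau]$. The error is negligible relative to $\|h\|^2\ge n^{-1/10}$. The function $\mathcal H(\cdot,1)$ has a strict maximum, equal to $-1$, at $y=1$. Furthermore, $\mathcal S$ is concave in $1/s$, because $\tilde L$ is jointly concave in $(w,1/s)$. The supremum is therefore attained in $[\tau/2,2\tau]$, and
$$
\mathcal A(\Delta_0)=-\tau\|h\|^2/2+O_\prec(n^{-1/6}). \tag{9}
$$

*Step 4: localization.* We have $\mathcal H(1,\nu)=-1$ and $\partial_y\mathcal H(1,\nu)=\nu^3-1$. If $\big|\|\Delta\|/\rho_0-1\big|\ge\eta$, then either $|\rho/\rho_0-1|\ge\eta/2$ or $|\alpha|\ge\eta\rho_0/2$. In both cases (8) exceeds (9) by at least $c_\eta\|h\|^2$.

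Apply Proposition 1 to the ball $\|\Delta\|\le2\rho_0$, and apply its first inequality to the subset just described. The minimum over the ball is $-(1+o(1))\tau\|h\|^2/2$, and it is attained only where $\big|\|\Delta\|/\rho_0-1\big|<\eta$. Such points are interior, so by convexity this is the global minimum. ∎

We now turn to predictions. Put $V(a)=\theta(a)-\theta(0)$ and define
$$
\zeta_n(a,b):=n^{1/3}\,Zb\cdot V(a)\qquad\text{for }a\cdot b=0 .
$$
The restriction matters. If $b$ is orthogonal to $a$ and $a'$, then $Zb$ is a Gaussian vector independent of $V(a)$ and $V(a')$. Let $\mathcal T$ be the set of orthogonal pairs with $\|a\|\le a_{\max}$ and $\|b\|\le1$, where $a_{\max}$ is any constant. Let $\mathbf c\in\mathbb R^K$ be the vector of probe residuals at $\theta(0)$.

**Lemma 5 (The Gaussian field).** In finite-dimensional distributions, $(\zeta_n,\mathbf c)\Rightarrow(\zeta,\mathbf T)$. Here $\mathbf T$ consists of $K$ independent copies of $T$, and $\zeta$ is an independent centered Gaussian field with
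$$
\begin{aligned}
\mathbb E\,\zeta(a,b)\zeta(a',b')={}&\frac{\kappa^2}2(b\cdot b')\big(\|a\|^{4/3}+\|a'\|^{4/3}-\|a-a'\|^{4/3}\big)\\
&+\frac{2\kappa^2}3\,\frac{(b\cdot a')(a\cdot b')}{\|a-a'\|^{2/3}} .
\end{aligned} \tag{10}
$$
The last term is zero when $a=a'$. On $\mathcal T\cap\{\|a\|\ge1/n\}$, for any choice of minimizers, $\zeta_n$ is asymptotically equicontinuous and its supremum has bounded moments.

*Proof.* We are free to add probes, since they do not affect $V(a)$. Lemma 4 and the triangle inequality give $\|V(a)\|\le Cn^{-1/3}$ w.o.p. for each $a$. In addition, $V$ is always bounded.

*Increments.* Let $(a,b),(a',b')\in\mathcal T$ be at distance at most $\delta\le1$. Let $e$ be the coordinate vector of an additional probe, and set
$$
d=\max(\delta^{3/5},n^{-1/20}),\qquad a''=a+de,\qquad \lambda=\frac{b'\cdot a}d,\qquad b''=b'-\lambda e .
$$
Then $|\lambda|\le\delta/d$. The vector $b$ is orthogonal to $a$ and $a''$, and $b''$ is orthogonal to $a'$ and $a''$. We have
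$$
\begin{aligned}
\zeta_n(a',b')-\zeta_n(a,b)={}&\lambda\zeta_n(a',e)+\big[\zeta_n(a',b'')-\zeta_n(a'',b'')\big]\\
&+\zeta_n(a'',b''-b)+\big[\zeta_n(a'',b)-\zeta_n(a,b)\big].
\end{aligned}
$$
Each of the four terms is conditionally Gaussian, and Lemma 4 bounds its variance. Hence, for every $q$,
$$
\|\zeta_n(a',b')-\zeta_n(a,b)\|_{L^q}\le C_q\big(\delta/d+d^{2/3}\big)\le C_q\big(\delta^{2/5}+n^{-1/30}\big). \tag{11}
$$

*Equicontinuity.* Let $\mathcal T_n$ be an $n^{-6}$-net of $\mathcal T$. Chain along dyadic nets down to scale $n^{-1/12}$, and join each point of $\mathcal T_n$ to the last net in one step. By (11) with $q$ large, the largest increment at scale $2^{-j}$ has $L^q$ norm at most $C2^{-j/5}$. The largest final increment has norm at most $Cn^{-1/60}$. This proves equicontinuity and the moment bound on $\mathcal T_n$.

Now take any $(a,b)\in\mathcal T$ with $\|a\|\ge1/n$. Using a net for a slightly larger $a_{\max}$, choose $(a',b')\in\mathcal T_n$ with $\|a'-a-n^{-3}b\|\le n^{-6}$ and $\|b'-b\|\le Cn^{-2}$. Inequality (2) gives
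$$
\zeta_n(a,b)\le\zeta_n(a',b')+Cn^{-5/3}\|Z\|_{op}
$$
for every choice of $\theta(a)$. Moving by $-n^{-3}b$ gives a matching lower bound. Both properties therefore extend beyond the net.

*Normality.* Define
$$
Y_n(a):=n^{1/3}\big[F_a(\theta(0))-F_a(\theta(a))\big].
$$
Given the base sample, this is a Lipschitz function of $Za$, and its gradient in $Z$ is $n^{1/3}V(a)a^\top$ almost everywhere. Its conditional mean depends only on $\|a\|$. Proposition 2 thus applies to any linear combination of the coordinates of $Z^\top\theta(0)$ and of differences $Y_n(a_1)-Y_n(a_2)$ with $\|a_1\|=\|a_2\|$.

Regard $(Z,Z')$ as $2K$ probes. Evaluating $V(a')$ at $Z_\lambda$ means evaluating $V$ at $(\lambda a',\sqrt{1-\lambda^2}\,a')$. By Lemma 4 and polarization, its inner product with $V(a)$, multiplied by $n^{2/3}$, converges in $L^1$ to $\mathcal K_{a,a'}(\lambda\,a\cdot a')$, where
$$
\mathcal K_{a,a'}(z):=\frac{\kappa^2}2\Big(\|a\|^{4/3}+\|a'\|^{4/3}-\big(\|a\|^2+\|a'\|^2-2z\big)^{2/3}\Big).
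$$
The $L^1$ norms are bounded uniformly in $\lambda$. The cross terms with $\theta(0)$ vanish, since Lemma 3(b) gives
$$
2V(a)\cdot\theta(0)=\|\theta(a)\|^2-\|\theta(0)\|^2-\|V(a)\|^2\prec n^{-1/2}.
$$
So the differences of $Y_n$ are asymptotically jointly Gaussian, with covariances given by the kernel $\int_0^{a\cdot a'}\mathcal K_{a,a'}(z)\,dz$. They are asymptotically independent of $Z^\top\theta(0)$, whose limit is $\mathcal N(0,\beta^2I_K)$. The noise of the probes is independent of all these variables.

Finally, for orthogonal $a,b\ne0$, let $a(s)$ be the great circle with $a(0)=a$ and $\dot a(0)=b$, traversed at constant speed. Then $\frac d{ds}Y_n(a(s))=\zeta_n(a(s),\dot a(s))$ for almost every $s$. By (11),
$$
\limsup_n\Big\|\frac{Y_n(a(s))-Y_n(a)}s-\zeta_n(a,b)\Big\|_{L^2}\le Cs^{2/5}.
$$
Letting $s\to0$ gives the joint Gaussian limit of $\zeta_n$. Its covariance is the mixed derivative of the kernel along two such circles, namely
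$$
(b\cdot b')\,\mathcal K_{a,a'}(a\cdot a')+(b\cdot a')(a\cdot b')\,\mathcal K_{a,a'}'(a\cdot a').
$$
This is (10). It is continuous at $a=a'$, because $(b\cdot a')(a\cdot b')=O(\|a-a'\|^2)$. ∎

To return to ordinary fits, let $S$ be a set of probes, and let $\theta_S$ be the fit to the base sample together with $S$. Let $u^S\in\mathbb R^K$ contain its dual variables on $S$, and zeros elsewhere. Then $\theta_S$ minimizes $F_{u^S}$. For $b\perp u^S$, we write $\zeta_n(u^S,b)=n^{1/3}Zb\cdot(\theta_S-\theta_\emptyset)$, which agrees w.o.p. with the earlier definition for this choice of minimizer.

**Lemma 6 (Data-dependent tilts).**

(a) In probability, $u^S-\psi(\mathbf c)\mathbf 1_S\to0$ and $Z^\top(\theta_S-\theta_\emptyset)-\tau u^S\to0$.

(b) Let $b_n^S\perp u^S$ have bounded moments, and suppose that $b_n^S-b^S(\mathbf c)\to0$ in probability for almost everywhere continuous functions $b^S$. Then, jointly over nonempty $S$,
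$$
\zeta_n(u^S,b_n^S)\Rightarrow\zeta\big(\psi(\mathbf T)\mathbf 1_S,\,b^S(\mathbf T)\big),
$$
and the joint second moments converge.

*Proof.* The function $\Lambda_n=n^{-1/3}Y_n$ is convex. By Lemma 4 it converges pointwise in probability to $\tau\|a\|^2/2$. By convexity, it and its subgradients converge uniformly on compact sets. W.o.p., $Z^\top(\theta_S-\theta_\emptyset)$ is a subgradient at $u^S$. The optimality conditions then say that $u^S$ maximizes $a\cdot\mathbf c-\Lambda_n(a)$ over $U^S\times\{0\}$. This gives (a).

The convergence in (b) follows from (a) and Lemma 5. On $\{\|u^S\|\ge1/n\}$, Lemma 5 also bounds the fourth moments. By Lemma 3(b) and exchangeability, the complement has probability at most $n^{-1+o(1)}$. The entries of $Z^\top(\theta_S-\theta_\emptyset)$ are differences of residuals, so $n^{-1/3}\zeta_n(u^S,b_n^S)$ has bounded moments. The complement therefore contributes at most $n^{-1/3+o(1)}$ to the second moment. ∎

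### A.3 The limit law of the cross-validation error

We repeatedly write a difference of two values of $\phi$ as a divided difference times the difference of the arguments. For probe $i$, Lemma 6(a) shows that both arguments are $\mathbf c_i+o_P(1)$. Since $T$ has a density, the divided difference is $\phi'(\mathbf c_i)+o_P(1)$. It has bounded moments by Lemma 2.

**Lemma 7 (Second moment).** For each fixed $M$,
$$
n^{2/3}\,\mathbb E\big(\mathrm{CV}_M-R(\hat\theta)\big)^2\to\sigma_M^2\le CM^{-1/3},
$$
where $C$ does not depend on $M$.

*Proof.* For a fold $I$, let $\xi_I=M^{-1}\sum_{i\in I}\phi(c_i^I)-R(\hat\theta^{-I})$. By (5), the CV error is the average of the $\xi_I$ up to $O_\prec(n^{-1/2})$. Diagonal terms contribute $O(1/n)$ to its second moment. It remains to find the limit of $n^{2/3}\mathbb E\,\xi_I\xi_{I'}$ for distinct folds.

Let $\xi_I^\circ$ and $\xi_{I'}^\circ$ be the same quantities computed from $\hat\theta^{-(I\cup I')}$. Both $\xi_I$ and $\xi_I^\circ$ have mean zero given the data outside $I$, and likewise for $I'$. This gives the identity of Kumar et al. (2013),
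$$
\mathbb E\,\xi_I\xi_{I'}=\mathbb E\,(\xi_I-\xi_I^\circ)(\xi_{I'}-\xi_{I'}^\circ).
$$
Take $I\cup I'$ as the probes. By (5),
$$
n^{1/3}(\xi_I-\xi_I^\circ)=-M^{-1}\zeta_n(u^{I'},b)+O_\prec(n^{-1/6}),
$$
where $b$ is a vector of divided differences supported on $I$. The same holds with the folds exchanged. The two vectors have disjoint supports, so only the second term of (10) contributes. Lemma 6 gives the limit $\sigma_M^2$.

For the bound, use $|A|^2\le B\sum_i\phi'(T_i)^2$ and $B\le CM$ in Definition 2. ∎

The next lemma compares the held-out losses in a single fold with the adjusted residuals $t_i=r_i+\tau u_i$ of the full fit.

**Lemma 8 (A single fold).** For $|I|=M$, let
$$
D_I:=\frac1M\sum_{i\in I}\big[\phi(c_i^I)-\phi(t_i)\big].
$$
Then $\limsup_n n^{1/3}\|D_I\|_{L^{3/2}}\le CM^{-1/6}$, where $C$ does not depend on $M$.

*Proof.* Divide the sample into folds of size $M$, one of which is $I$. For $i$ in any fold $I'$, put
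$$
e_i:=c_i^{I'}-t_i=x_i\cdot(\hat\theta-\hat\theta^{-I'})-\tau u_i .
$$
Then $D_I=d_I\cdot e_I/M$, where $d$ is the vector of divided differences. Set $A_I=d_I\cdot u_I/M$. Define $D^0,d^0,A^0$ in the same way for the loss $t^2/2$, so that $d_i^0=(c_i^{I'}+t_i)/2$.

Take $I\cup I'$ as the probes, with $I'\ne I$. The vector $b=(A^0_{I'}d_I,\,-A_Id^0_{I'})/M$ is orthogonal to $u^{I\cup I'}$. The terms in $\tau$ therefore cancel, and we obtain the exact identity
$$
n^{1/3}\big(A^0_{I'}D_I-A_ID^0_{I'}\big)=\zeta_n(u^{I\cup I'},b)-\zeta_n(u^{I'},b\mathbf 1_I)-\zeta_n(u^I,b\mathbf 1_{I'}).
$$
By (10), $\operatorname{Var}\zeta(a,b)=\kappa^2\|a\|^{4/3}\|b\|^2$. In the limit, $\|a\|^2\le CM$ and $\mathbb E\|b\|^2\le C/M$. By Lemma 6, the right-hand side has limiting $L^2$ norm at most $CM^{-1/6}$.

Average over all folds $I'$, and denote such averages by bars. The term $I'=I$ has weight $O(1/n)$ and is negligible, so
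$$
\limsup_n n^{1/3}\big\|\bar A^0D_I-A_I\bar D^0\big\|_{L^2}\le CM^{-1/6}.
$$
By (5) and Lemma 7 for the loss $t^2/2$, the same bound holds for $n^{1/3}\|\bar D^0\|_{L^2}$. Also, $\limsup_n\|A_I\|_{L^6}\le C$.

Finally, (2) gives $u_{I'}\cdot c^{I'}\ge u_{I'}\cdot r_{I'}\ge0$, while $u_it_i\ge\tau u_i^2$. At least $n-p$ of the $u_i$ are endpoints of $U$, so $\bar A^0\ge c$. Hölder's inequality completes the proof. ∎

*Proof of Theorem 1.* Lemma 7 gives the second moment. Let $W_n=n^{1/3}(\mathrm{CV}_m-R(\hat\theta))$. By (5), $W_n$ is the average of $n^{1/3}D_{I_j}$ over all folds, up to $o(1)$ in $L^1$.

These variables are exchangeable, and they are bounded in $L^{3/2}$ by Lemma 8. Fix $J\ge2$ and truncate them at level $J^{1/3}$. The truncation costs $CJ^{-1/6}$ in $L^1$. After truncation, the average of the first $J$ variables differs from the average of all of them by at most $J^{1/3}J^{-1/2}$ in $L^2$.

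Let $I=I_1\cup\dots\cup I_J$. By Lemma 8, we may also subtract $n^{1/3}D_I$ at a cost of $CJ^{-1/6}$. The terms $\phi(t_i)$ then cancel, which leaves
$$
\limsup_n\|W_n-W_{n,J}\|_{L^1}\le CJ^{-1/6},\qquad
W_{n,J}:=\frac{n^{1/3}}{mJ}\sum_{j=1}^J\sum_{i\in I_j}\big[\phi(c_i^{I_j})-\phi(c_i^I)\big]. \tag{12}
$$
The statistic $W_{n,J}$ involves only $J+1$ fits.

Take $I$ as the probes. Then $W_{n,J}=-(mJ)^{-1}\sum_j\zeta_n(u^{I\setminus I_j},b_j)$, where $b_j$ is a vector of divided differences supported on $I_j$. Lemma 6 gives
$$
W_{n,J}\Rightarrow-\frac1{mJ}\sum_{j=1}^J\zeta\big(\psi(\mathbf T)\mathbf 1_{I\setminus I_j},\,\phi'(\mathbf T)\mathbf 1_{I_j}\big).
$$
Given $\mathbf T$, the limit is centered Gaussian. Let $(A_j,B_j)$ be the variables of Definition 2 formed from the coordinates of $\mathbf T$ in $I_j$. By (10), the conditional variance is
$$
\frac{\kappa^2}{m^2J^2}\sum_j\Big(\sum_{k\ne j}B_k\Big)^{2/3}\sum_{i\in I_j}\phi'(T_i)^2\;+\;\frac{2\kappa^2}{3m^2J^2}\sum_{j\ne k}\frac{A_jA_k}{(B_j+B_k)^{1/3}} .
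$$
The first term has mean $O(J^{-1/3})$. The second converges to $\sigma_m^2$ by the law of large numbers for U-statistics. The limit law of $W_{n,J}$ therefore tends to $\mathcal N(0,\sigma_m^2)$ as $J\to\infty$. Together with (12), this proves that $W_n\Rightarrow\mathcal N(0,\sigma_m^2)$. ∎
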